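\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\di}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}{\Large\bf Binary jumps in continuum with conserved center of mass: subdiffusion at every density}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent Consider infinitely many particles in $\R^d$, $d\ge2$, which move only by simultaneous opposite jumps of pairs. Every Poisson measure is reversible, isolated particles cannot move, and no finite group of particles can travel on its own. We prove that, at every density $z>0$, the equilibrium density fluctuations at length scale $N$ and time scale $N^4$ converge to an Ornstein--Uhlenbeck process of fourth order. Its transport coefficient is given by a variational formula and is strictly positive. In dimensions two and three we obtain the exact $t^{-d/4}$ asymptotics of density correlations. These are the predictions of linear fracton hydrodynamics. For jumps of finite range, we also show that the transport coefficient equals $\exp(-z^{-1/(d-1)+o(1)})$ as $z\to0$, whereas in dimension one it vanishes at low density.
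}

\section{Introduction}

We study the Markov process on the space $\Gamma$ of locally finite subsets of $\R^d$ with generator
\begin{equation}\label{gen}
(LF)(\gamma)=\sum_{\{x_1,x_2\}\subset\gamma}\int dh\,q(x_2-x_1,h)\big(F(\gamma\setminus\{x_1,x_2\}\cup\{x_1+h,x_2-h\})-F(\gamma)\big).
\end{equation}
Finkelshtein, Kondratiev, Kutoviy and Lytvynov \cite{FKKL}, motivated by \cite{BMT}, constructed this process in Poisson equilibrium. They found its limits when the jumps are made very short or very long, and treated a Vlasov limit for binary jumps in \cite{FKKL2}. All these limits alter the microscopic rates. Here we keep the rates and the density fixed, and determine how the density behaves at large distances and times.

Each jump in \eqref{gen} preserves the center of mass, or dipole moment. Physicists predict that this replaces the heat equation by an equation of fourth order, so that a wave of length $N$ relaxes in time $N^4$ and correlations decay like $t^{-d/4}$ \cite{GLN,FSDPK,HLR}. The theory is known as fracton hydrodynamics. It presupposes that the system does not freeze, which is a real issue: one-dimensional lattice models of this kind freeze below a critical density \cite{MKH,PSFHS}. The mean-field derivation in \cite{HLR} is restricted to high density for this reason.

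The closest rigorous results are of three kinds. Fourth order hydrodynamic limits are known for Ginzburg--Landau interfaces, in the gradient case \cite{Nis} and in a one-dimensional non-gradient case with Gaussian equilibrium and uniformly elliptic rates \cite{Savu}. Diffusive equilibrium fluctuations are known for uniformly elliptic non-gradient diffusions with Poisson equilibrium \cite{GGM,GMN}. For the Kob--Andersen lattice gas, which is kinetically constrained and diffusive, transport coefficients and relaxation times have been estimated by means of mobile droplets \cite{TBF,MST,Sha}. The dynamics \eqref{gen} is at once of fourth order, non-gradient and kinetically constrained. We know of no earlier proof of the subdiffusive limit for such a system, at any density. Varadhan's non-gradient method \cite{Var} does not apply as it stands, because for $q$ of finite range the dynamics in a box is not ergodic, even with the particle number and the center of mass fixed.

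Section~\ref{s2} describes the process in the Fock space. In Section~\ref{s3} we show that two distant particles can perform opposite jumps, at the optimal cost, with the help of a rare droplet. The picture of an active bubble that thaws its surroundings comes from \cite{MKH}, and the use of paths of a mobile droplet follows the work on the Kob--Andersen model. In Section~\ref{s4} we turn this into a recursion between consecutive levels of the Fock space, and deduce that a density wave with small wave vector $k$ relaxes in time $O(|k|^{-4})$.

Our main result, Theorem~\ref{main} in Section~\ref{s5}, identifies the limit of the semigroup under the subdiffusive scaling. It yields the $t^{-d/4}$ law for $d=2,3$. In Section~\ref{s6} we deduce that the finite-dimensional distributions of the fluctuation field converge. Section~\ref{s7} gives the low density behavior of the transport coefficient, up to a logarithm in the exponent, and shows that the restriction $d\ge2$ is necessary. The nonlinear hydrodynamic limit is not addressed.

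\section{The dynamics in the Fock space}\label{s2}

Let $d\ge2$, and let $q:(\R^d)^2\to[0,\infty)$ be a measurable function such that:
\begin{itemize}
\item[(A1)] $q(-x,h)=q(x,-h)$ and $q(x,h)=q(2h-x,h)$;
\item[(A2)] $x\mapsto\int q(x,h)(1+|x|+|h|)^4\,dh$ belongs to $L^1(\R^d)\cap L^\infty(\R^d)$;
\item[(A3)] $q$ is bounded below by a positive constant near $(0,0)$.
\end{itemize}
An example is $q(x,h)=\mathbf 1\{|h|\le1,\ |x-h|\le1\}$. After a dilation of space, which multiplies the density by a constant, we may assume that (A3) holds on $\{|x|,|h|\le10d\}$.

Let $\pi_z$ be the Poisson measure of intensity $z>0$, with expectation $\E$. We use freely the Mecke identity
$$\E\sum_{x_1,\dots,x_n\in\gamma\text{ distinct}}G(\gamma,x_1,\dots,x_n)=z^n\int\E\, G(\gamma\cup\{x_1,\dots,x_n\},x_1,\dots,x_n)\,dx.$$
Norms without a subscript are $L^2$-norms, and the Fourier transform is unitary. A function on $\Gamma$ is \emph{local} if it depends only on the points in a bounded set. Constants $C$ change from line to line. They may depend on $d,q,z$ and on fixed test functions, but in Lemma~\ref{quad} and Sections~\ref{s3}, \ref{s4} and \ref{s7} they do not depend on $z$.

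Write a jump as $\{c\pm u\}\to\{c\pm v\}$, and set
\begin{gather*}
\nabla_{c,u,v}F(\gamma)=F(\gamma\cup\{c\pm v\})-F(\gamma\cup\{c\pm u\}),\\
\mu(du,dv)=2^{d-2}z^2q(-2u,v-u)\,du\,dv,\qquad\varrho=1+|u|+|v|.
\end{gather*}
By (A1), $\mu$ is symmetric in $u,v$. By (A2), $\varrho^4\mu$ is finite and its marginals have bounded densities. Let $\cH_0=L^2(\mu\otimes\pi_z)$ and $\cH=L^2(dc\otimes\mu\otimes\pi_z)$. The Dirichlet form of \eqref{gen} is
\begin{equation}\label{form}\cE(F,G)=\la\nabla F,\nabla G\ra_{\cH},\qquad\cE(F):=\cE(F,F).\end{equation}
By \cite[Theorem~1 and Proposition~3]{FKKL}, this form is closable on bounded continuous cylinder functions, and its closure is associated with a conservative $\pi_z$-symmetric Hunt process. We write $L$ for the generator and $(\gamma_t)_{t\ge0}$ for the process started from $\pi_z$. Passing to a.e.\ convergent subsequences shows that \eqref{form} holds on all of $D(\cE)$.

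We recall the chaos expansion \cite{LP}. Put $\di_xF(\gamma)=F(\gamma\cup\{x\})-F(\gamma)$. Each $F\in L^2(\pi_z)$ is an orthogonal sum $\sum_{n\ge0}F_n$, where $F_n$ is determined by the symmetric kernel $f_n(x_1,\dots,x_n)=\E\,\di_{x_1}\cdots\di_{x_n}F$, and $\|F_n\|^2=z^n\|f_n\|^2/n!$. Let $\cN F=\sum nF_n$ be the number operator, with domain $\DD$. For $F\in\DD$, the function $\di_xF$ has kernels $f_{n+1}(x,\cdot)$, and $z\int\|\di_xF\|^2dx=\|\cN^{1/2}F\|^2$.

We have $\nabla=A+B$, where
$$A=\di_{c+v}+\di_{c-v}-\di_{c+u}-\di_{c-u},\qquad B=\di_{c+v}\di_{c-v}-\di_{c+u}\di_{c-u}.$$
This decomposition underlies the three-diagonal form of $L$ found in \cite{FKKL}. We also write it as $\nabla=\sum_\xi\pm\di_\xi$, the sum being over four singletons and two pairs $\xi$. By (A2),
\begin{equation}\label{Nbound}\sum_\xi\|\varrho\,\di_\xi F\|_\cH\le C\|\cN F\|.\end{equation}
Bounded local functions belong to $\DD$. The cylinder functions $\exp\sum_{x\in\gamma}\varphi(x)$ with $0\ge\varphi\in C_0(\R^d)$ span a dense space invariant under $e^{-t\cN}$, hence a core for $\cN$. So $\DD\subset D(\cE)$, and $\DD$ is a core for $\cE$.

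Let $\hat\di_pF$ be the Fourier transform of $x\mapsto\di_xF$. For $r\ge1$, define
$$\omega_r(p)=(|p|\wedge1)(|p|\wedge r^{-1}),\qquad[F]_r^2=\int\omega_r(p)^2\|\hat\di_pF\|^2dp=\sum_n[F_n]_r^2.$$
Note that $\omega_r\le(r'/r)\omega_{r'}$ for $r\le r'$, and $\omega_r(p-p')\le4(\omega_r(p)+\omega_r(p'))$. The Fourier transform of $AF$ in $c$ is $\lambda(p)\hat\di_pF$, where $\lambda(p)=2\cos(p\cdot v)-2\cos(p\cdot u)$. Therefore
\begin{equation}\label{Abound}\|AF\|\le C[F]_1\le C\|\cN^{1/2}F\|.\end{equation}

\begin{lemma}\label{quad}
If $|b(p,p')|\le(\omega_r(p)+\omega_r(p'))(g(p)+g(p'))$ with $g\in L^2(\R^d)$, then for $F\in\DD$
$$\int\Big\|\int b(p,k-p)\,\hat\di_p\hat\di_{k-p}F\,dp\Big\|^2dk\le Cz^{-1}\|g\|^2[\cN^{1/2}F]_r^2.$$
\end{lemma}

\begin{proof}
By the Cauchy inequality in $p$ and symmetry, the left side is at most $C\|g\|^2\iint\omega_r(p)^2\|\hat\di_{p'}\hat\di_pF\|^2dp\,dp'$. Now integrate over $p'$.
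\end{proof}

We need two cut-offs. Let $\eta(t)=\min\{1,(2-2t)_+\}$. Since $A$ and $B$ lower the degree by one and two respectively, for $m\in\mathbb N$
\begin{equation}\label{cut1}
\big\|\nabla\eta(\cN/m)F-\eta((\cN+2)/m)\nabla F\big\|\le\frac2m\|AF_{\le m}\|,\qquad F_{\le m}:=\sum_{n\le m}F_n.
\end{equation}
Next, let $\iota(x)=x$ or $\iota(x)=|x|$, and let $\theta$ be a bounded Lipschitz function on the range of $\iota$. For a finite set $\xi$, let $\Theta_\xi$ multiply the kernel $f_n(x_1,\dots,x_n)$ by
$$\theta\big(\max\{\iota(x):x\in\xi\cup\{x_1,\dots,x_n\}\}\big),$$
the maximum being taken coordinatewise. Put $\Theta=\Theta_\varnothing$, with $\Theta1=1$. Then $\di_\xi\Theta=\Theta_\xi\di_\xi$, and so
\begin{equation}\label{cut2}
\nabla\Theta F=\Theta_{\{c\}}\nabla F+\sum_\xi\pm(\Theta_\xi-\Theta_{\{c\}})\di_\xi F.
\end{equation}
The arguments of $\theta$ in $\Theta_\xi$ and $\Theta_{\{c\}}$ differ by at most $C\varrho$. For $\iota(x)=|x|$ and a decreasing cut-off $\theta$, the operator $\Theta$ is an average of conditional expectations, a device also used in \cite{GGM}.

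\section{Long-range jumps}\label{s3}

In this section $F$ is bounded and local, and $a\in\R^d$, $|a|\le1$. Set
$$\Delta^a_{x,y}F(\gamma)=F(\gamma\cup\{x+a,y\})-F(\gamma\cup\{x,y+a\}),\qquad\beta(z)=z^{-\frac1{d-1}}|\log z|^{\frac d{d-1}}.$$

\begin{proposition}\label{long}
For each $r\in\mathbb N$ there is a weight $W_r(x)=W_r(x,\gamma)\ge1$, which does not depend on $F$ or $a$ and whose law does not depend on $x$, such that
\begin{equation}\label{longeq}
\iint_{|x-y|\le r}\E\big[W_r(x)^{-1}|\Delta^a_{x,y}F|^2\big]dx\,dy\le Cz^{-2}r^{d+2}\cE(F).
\end{equation}
The number $\kappa(z)=\sup_r\E W_r$ is finite, and $\kappa(z)\le e^{C\beta(z)}$ for $z\le1/2$. There is $W_*=W_*(z)<\infty$ such that $\pi_z(W_r>W_*)=O(r^{-p})$ for every $p$.
\end{proposition}

We first show that a droplet of $n$ particles can reach a distance of order $n$. A \emph{step} replaces two points $x_i,x_j$ by $x_i+h,x_j-h$, where $|h|\le1$ and the two points are at distance at most $3$ both before and after. The reverse of a step is a step.

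\begin{lemma}\label{drop}
Let $n\le n'\le2n$. Suppose $x_1,\dots,x_{n'}$ have diameter at most $n/2$ and $x_1=\dots=x_n$. Then at most $Cn^4$ steps bring all the points to their barycenter, within the ball of radius $3n$ about the initial position of $x_1$.
\end{lemma}

\begin{proof}
Suppose two tuples $y,y'$ have the same sum, and some tree on their index set has all edges of length at most $1$ in both tuples. This remains true along the segment $[y,y']$. Divide the segment into $\lceil\sum|y_i'-y_i|\rceil$ equal increments $\delta$, so that $\sum\delta_i=0$ and $\sum|\delta_i|\le1$. To realize one increment, use each edge $ij$ once, moving $j$ by $h$ and $i$ by $-h$, where $h$ is the sum of $\delta$ over the branch on the side of $j$. At every stage the displacement of a vertex is minus a sum of $\delta$ over disjoint branches, so it has length at most $1$. Hence these moves are steps.

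Now suppose the first $j\ge n$ points have been brought to their barycenter $\bar x$. Then $|x_{j+1}-\bar x|\le j/2$. By the first paragraph we can spread the $j$ points with unit spacing, symmetrically about $\bar x$, along a line through $x_{j+1}$. One of them is then within distance $1$ of $x_{j+1}$. By the first paragraph again, we can collapse all $j+1$ points. Each of these operations takes at most $Cn^3$ steps.
\end{proof}

Call $s+[0,1)^d$ the \emph{cell} of $s\in\Z^d$, and let $\lfloor x\rfloor$ be the site whose cell contains $x$. Fix large integers $C_0,C_1$. For an integer $R\ge R_0:=\lceil C_0(z+z^{-1/(d-1)})\rceil$ and $s\in\Z^d$, put
$$n=12dR,\qquad\ell=R^{C_1R},\qquad\Lambda_i=s+2Ri\,\mathbf e_1+[-R,R)^d\quad(0\le i\le\ell).$$
Let $\Lambda_i^+$ be the ball of radius $5n$ concentric with $\Lambda_i$. A configuration is \emph{$(s,R)$-good} if
\begin{itemize}
\item[(a)] each $\Lambda_i$ contains at least $n+2$ points;
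\item[(b)] each $\Lambda_i^+$ contains at most $R^{d+1}$ points;
\item[(c)] some cell in $\bigcup_i\Lambda_i$ contains at least $n+2$ points.
\end{itemize}
It is \emph{almost good} if this holds with $R^{d+1}+2$ in (b). Adding two points to a good configuration gives an almost good one.

For large $C_0$, the mean number of points is at least $2(n+2)$ in (a) and at most $R^{d+1}/2$ in (b). Since $R^{-d}\le z\le R$, a given cell satisfies (c) with probability at least $\ell^{-1/2}$ if $C_1$ is large. So (c) fails with probability at most $e^{-\sqrt\ell}$. With the Chernoff bound for (a) and (b), we get
\begin{equation}\label{bad}\pi_z(\gamma\text{ is not $(s,R)$-good})\le R^{CR}e^{-zR^d/C}.\end{equation}

For $b\in\zeta\in\Gamma$, let $\zeta^b$ be $\zeta$ with $b$ moved to $b+a$. If $\zeta$ is almost $(s,R)$-good, let
$$O_{s,R}(\zeta)=\max\big\{|F(\zeta^b)-F(\zeta^{b'})|:b,b'\in\zeta\cap(s+[-2R,2R]^d)\big\}.$$
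Otherwise let $O_{s,R}(\zeta)=0$.

\begin{lemma}\label{osc}
We have $\sum_{s\in\Z^d}\E\,O_{s,R}^2\le R^{CR}\cE(F)$.
\end{lemma}

\begin{proof}
Fix $s$, an almost good $\zeta$, and $b\ne b'$. Let $\Lambda_m$ contain the cell in (c). For $i\le m$ choose $n$ particles $\xi_i\subset(\zeta\cap\Lambda_i)\setminus\{b,b'\}$, with $\xi_m$ in one cell. Give each particle $x\in\zeta$ the reference position $\lfloor x\rfloor$. We prescribe moves of the reference positions, and each particle follows with its fixed offset $x-\lfloor x\rfloor$. In $\zeta^b$ the reference position of $b$ is $\lfloor b\rfloor+a$.

Let $\mathcal C_i$ collapse the reference positions of $\xi_i$ to their barycenter. Thus $\mathcal C_m$ does nothing. Consider the chain
$$\zeta^b=\mathcal C_m\zeta^b\to\mathcal C_{m-1}\zeta^b\to\dots\to\mathcal C_0\zeta^b\to\mathcal C_0\zeta^{b'}\to\dots\to\mathcal C_m\zeta^{b'}=\zeta^{b'}.$$
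Each arrow affects only $\xi_i\cup\xi_{i-1}$ for some $i\ge1$, or only $\xi_0\cup\{b,b'\}$, in which case we put $i=0$. At both ends of the arrow, the reference positions of these particles satisfy the assumptions of Lemma~\ref{drop} and have the same barycenter. Collapsing one end and reversing the collapse of the other realizes the arrow inside $\Lambda_i^+$. We get a path of at most $C\ell n^4$ jumps of pairs at distance at most $3+\sqrt d$.

Each configuration on this path arises from $\zeta$ by translating $k\le2n+2$ particles within $\Lambda=\Lambda_0^+\cup\Lambda_i^+$. Let $\delta\in(\R^d)^k$ be the tuple of translations, and $h$ the vector of the next jump. Both are determined by the cells and roles of at most $2n+2$ particles and by the number of the step. So, for given $i$, the triple $(k,\delta,h)$ ranges over a deterministic set of cardinality at most $R^{CR}$. For fixed $k,\delta$ and any $H\ge0$, two applications of the Mecke identity give
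\begin{equation}\label{count}
\E\Big[\mathbf 1_{\{|\zeta\cap\Lambda|\le M\}}\sum_xH(\zeta\setminus x\cup(x+\delta))\Big]\le M^k\,\E H,
\end{equation}
the sum being over $k$-tuples $x$ of distinct points of $\zeta$ with $x,x+\delta\in\Lambda^k$. We take $M=2R^{d+1}+4$. For $H$ we take the sum of the squared increments of $F$ under the jump $(h,-h)$, over all ordered pairs in $\Lambda_i^+$ at distance at most $3+\sqrt d$. Average the inequality
$$|\nabla_{c,u,u+h}F|^2\le2|\nabla_{c,u,v}F|^2+2|\nabla_{c,u+h,v}F|^2$$
over $|v-u|\le1$. By (A3), this gives $\E H\le C\|\mathbf 1_{\{c\in\Lambda_i^+\}}\nabla F\|^2$.

Finally, $O_{s,R}$ is at most the length of a path times its largest increment. Summing \eqref{count} over $i,k,\delta,h$, we get $\E\,O_{s,R}^2\le R^{CR}\sum_{i\le\ell}\|\mathbf 1_{\{c\in\Lambda_i^+\}}\nabla F\|^2$. Now sum over $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{long}]
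Let $\rho_s(\gamma)$ be the least $R\ge R_0$ for which $\gamma$ is $(s,R)$-good. Take $K_R=R^{C_2R}$ with $C_2$ so large that $\{\rho_s=R\}$ depends only on the points within distance $K_R/3$ of $s$, and that
$$V_s:=\sum_{R\ge R_0}K_R^{-1}O_{s,R}^2\quad\text{satisfies}\quad\sum_s\E V_s\le\cE(F).$$
Put $Z_s=2+|\gamma\cap(s+[0,1)^d)|+K_{\rho_s}$. A \emph{rod} is a set of $2r+1$ consecutive sites on a line parallel to a coordinate axis. Let $\Omega(x)$ be the largest average of $Z_s$ over a rod in $\lfloor x\rfloor+[-2r,2r]^d$, and define $W_r(x)=\Omega(x)^3$.

Since $d\ge2$, \eqref{bad} shows that $\rho_s<\infty$ a.s.\ and that
$$\kappa_p:=\sum_{R\ge R_0}K_R^2\,\pi_z(\rho_0=R)^{1/p}<\infty\qquad(p\ge2).$$
For $z\le1/2$, the terms with $R>C_p(z^{-1}|\log z|)^{1/(d-1)}$ are at most $2^{-R}$. Hence $\kappa_p\le e^{C_p\beta(z)}$. Along a rod, the variables $K_R\mathbf 1_{\{\rho_s=R\}}$ split into at most $K_R$ families of independent variables. By the Marcinkiewicz--Zygmund inequality and summation over $R$, the average of $Z_s$ over a rod differs from $\E Z_0\le C\kappa_p$ by at most $C_pr^{-1/2}\kappa_p$ in $L^p$. There are at most $Cr^d$ rods, so
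$$\|(\Omega-\E Z_0)_+\|_{L^p}\le C_p\,r^{d/p-1/2}\kappa_p.$$
Taking $p=2d$ gives the claims about $\kappa(z)$. Taking $p$ large gives the tail bound, with $W_*=(\E Z_0+1)^3$.

It remains to prove \eqref{longeq}. Let $|x-y|\le r$ and $\zeta=\gamma\cup\{x,y\}$. Join $\lfloor x\rfloor$ to $\lfloor y\rfloor$ by the lattice path $s_0,\dots,s_m$ that adjusts the coordinates in their natural order. It is covered by $d$ rods. Let $b_i\in\gamma$ be nearest to $s_i$ in the maximum norm, for $1\le i\le m$, and put $b_0=x$, $b_{m+1}=y$. Both $b_i$ and $b_{i+1}$ are within $\rho_{s_i}+2\le2\rho_{s_i}$ of $s_i$ in that norm. Since $\Delta^a_{x,y}F(\gamma)=F(\zeta^x)-F(\zeta^y)$,
$$|\Delta^a_{x,y}F(\gamma)|^2\le\Big(\sum_iO_{s_i,\rho_{s_i}(\gamma)}(\zeta)\Big)^2\le Cr\,\Omega(x)\sum_iV_{s_i}(\zeta).$$
Let $(2r+1)\nu_s(\zeta)$ be the largest number of points of $\zeta$ in the cells of a rod in $s+[-r,r]^d$. Then $0<\nu_{s_i}(\zeta)\le\Omega(x)$. By the Mecke identity, the left side of \eqref{longeq} is at most
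$$Cz^{-2}r\sum_s\E\big[V_s\,\nu_s^{-2}\,\#\{(x,y)\in\zeta^2:|x-y|\le r,\text{ the path contains }s\}\big].$$
Suppose $s$ lies on the $l$-th leg of the path. Then $\lfloor x\rfloor$ agrees with $s$ in the last $d-l$ coordinates, and $\lfloor y\rfloor$ agrees with $s$ in the first $l-1$. These conditions confine $x$ to $(2r+1)^{l-1}$ rods and $y$ to $(2r+1)^{d-l}$ rods. So there are at most $d(2r+1)^{d+1}\nu_s^2$ pairs, and \eqref{longeq} follows.
\end{proof}

\section{Relaxation of density waves}\label{s4}

For a function $\varphi$ on $\R^d$ and $N\ge1$, write $\varphi_N=N^{-d/2}\varphi(\cdot/N)$ and
$$X_N(\varphi)(\gamma)=\sum_{x\in\gamma}\varphi_N(x)-z\int\varphi_N(x)\,dx.$$
The map $z^{-1/2}X_N$ extends to an isometry of $L^2(\R^d)$ onto the first chaos. The compression of $e^{tL}$ to the first chaos commutes with translations. It is therefore a Fourier multiplier $S(k,t)\in[0,1]$, even in $k$, known as the intermediate scattering function.

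\begin{theorem}\label{relax}
For every $z>0$ there is $C(z)<\infty$ such that, for all $t>0$ and a.a.\ $k$,
$$S(k,t)\le\frac{C(z)}{t\,(|k|\wedge1)^4}.$$
For $z\le1/2$ one can take $C(z)=e^{C\beta(z)}$.
\end{theorem}

The proof rests on the following recursion, which will also be the main tool in Section~\ref{s5}.

\begin{lemma}\label{rec}
Let $F$ be bounded and local, let $n,r\in\mathbb N$, and put
$$e_n(r)^2=r^{-d-2}\int_{|a|\le1}da\iint_{|x-y|\le r}\big\|(\Delta^a_{x,y}F)_{n-1}\big\|^2dx\,dy.$$
Then
$$[F_n]_r\le Ce_n(r)+C_3\Big(\frac n{zr^d}\Big)^{1/2}[F_{n+1}]_r.$$
\end{lemma}

\begin{proof}
For $l=1,\dots,d$, let $\chi_l$ be a smooth probability density supported in the unit ball, with mean $\mathbf e_l/2$ and characteristic function $\phi_l$. The function
$$x\mapsto\int\chi_l(y)(\Delta^a_{x,x+ry}F)_{n-1}\,dy$$
has $L^2$-norm at most $Cre_n(r)$ in the variables $(l,a,x,\gamma)$. We have
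$$\Delta^a_{x,y}=(\di_{x+a}-\di_x)-(\di_{y+a}-\di_y)+(\di_{x+a}\di_y-\di_x\di_{y+a}).$$
So the Fourier transform of this function at $k$ is
$$(e^{ik\cdot a}-1)(1-\phi_l(rk))\hat\di_kF_n+(2\pi)^{-d/2}\int b(p,k-p)\hat\di_p\hat\di_{k-p}F_{n+1}\,dp,$$
where $b(p,p')=(e^{ip\cdot a}-e^{ip'\cdot a})\phi_l(rp')$. Since
$$\int_{|a|\le1}|e^{ik\cdot a}-1|^2da\,\sum_l|1-\phi_l(rk)|^2\ge r^2\omega_r(k)^2/C,$$
the first term has norm at least $r[F_n]_r/C$.

In the second term, $\hat\di_p$ and $\hat\di_{p'}$ commute. We may thus replace $b$ by its symmetrization
$$\tfrac12(e^{ip\cdot a}-e^{ip'\cdot a})(\phi_l(rp')-\phi_l(rp)).$$
As $\phi_l$ is a Schwartz function, this is bounded by $Cr\,\omega_r(p-p')(g(p)+g(p'))$ with $g(p)=(1+r|p|)^{-d}$. Since $\|g\|=Cr^{-d/2}$, Lemma~\ref{quad} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{relax}]
Let $F$ be bounded and local. Represent $\pi_z$ as the law of $\gamma'\cup\gamma$, where $\gamma',\gamma$ are independent with law $\pi_{z/2}$. Apply Proposition~\ref{long} at intensity $z/2$ to $F(\gamma'\cup\cdot)$, use the Cauchy inequality, and integrate over $\gamma'$. We get
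$$\iint_{|x-y|\le r}\E_{\gamma'}\big|\E_\gamma\Delta^a_{x,y}F(\gamma'\cup\gamma)\big|^2dx\,dy\le Cz^{-2}\kappa(z/2)r^{d+2}\cE(F).$$
For bounded $H$, the function $\gamma'\mapsto\E_\gamma H(\gamma'\cup\gamma)$ has the same kernels at intensity $z/2$ as $H$ has at intensity $z$. Its squared norm is therefore $\sum2^{-n}\|H_n\|^2$. Hence
$$e_n(r)^2\le C2^nz^{-2}\kappa(z/2)\cE(F)\quad\text{for all }n,r.$$
Take $r_n=2^n\lceil Cz^{-1/d}\rceil$ with $C$ large. Lemma~\ref{rec} and $\omega_{r_n}\le2\omega_{r_{n+1}}$ give
$$[F_n]_{r_n}\le Ce_n(r_n)+\tfrac14[F_{n+1}]_{r_{n+1}}.$$
The sequence $[F_n]_{r_n}$ is bounded, so iteration yields
$$[F_1]_1^2\le r_1^2[F_1]_{r_1}^2\le z^{-1}C(z)\cE(F),\qquad C(z):=Cr_1^2z^{-1}\kappa(z/2).$$
This extends to $D(\cE)$ by continuity. For $F=e^{tL}X_1(\varphi)$, the spectral theorem gives $\cE(F)\le t^{-1}\la X_1(\varphi),F\ra$. Thus $\int\omega_1^2S^2|\hat\varphi|^2\le C(z)t^{-1}\int S|\hat\varphi|^2$ for all $\varphi$, which proves the theorem.
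\end{proof}

\section{Subdiffusive scaling limit}\label{s5}

Let $\tau_xg(\gamma)=g(\gamma-x)$, so that $\nabla_{c,u,v}=\tau_c\nabla_{0,u,v}\tau_{-c}$. For a local $g\in\DD$, set
$$\overline\nabla g=\int\nabla_{0,u,v}\tau_xg\,dx\in\cH_0.$$
The integrand vanishes outside a set of $x$ whose measure is bounded uniformly in $u,v$. Hence $\int\|\nabla_{0,u,v}\tau_xg\|\,dx\in L^2(\mu)$, and the definition makes sense. For a symmetric matrix $M$, put $w^M=v\cdot Mv-u\cdot Mu$ and
\begin{equation}\label{var}
\sigma(M)=\inf_{g\in\DD\text{ local}}\|w^M+\overline\nabla g\|^2_{\cH_0},\qquad D_z(k)=z^{-1}\sigma(k\otimes k).
\end{equation}
This is the analogue of the variational formulas in \cite{Var,Savu}. The function $D_z$ is a nonnegative homogeneous polynomial of degree four. Let $\cD$ be the differential operator with symbol $D_z$.

\begin{theorem}\label{main}
Let $d\ge2$ and assume \textup{(A1)--(A3)}. For every $z>0$, $t\ge0$ and $\varphi\in L^2(\R^d)$,
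\begin{equation}\label{maineq}
e^{tN^4L}X_N(\varphi)-X_N(e^{-t\cD}\varphi)\to0\quad\text{in }L^2(\pi_z)\text{ as }N\to\infty.
\end{equation}
Moreover, $\cD$ is elliptic: $D_z(k)\ge|k|^4/(eC(z))$, with $C(z)$ from Theorem~\ref{relax}.
\end{theorem}

Let $j^M$ be the component of $w^M$ orthogonal to all $\overline\nabla g$. It is linear in $M$, and $\la j^M,w^M\ra=\|j^M\|^2=\sigma(M)$. For $\theta\in C_0^\infty(\R^d)$ and $j\in\cH_0$, define $I_N(\theta,j)\in\cH$ as $\theta_N(c)\tau_cj$. Then
$$\la I_N(\theta,j),I_N(\theta',j')\ra=\la\theta,\theta'\ra\la j,j'\ra.$$
Fix $\psi\in C_0^\infty(\R^d)$, and expand its Hessian as $\sum_\alpha\theta^\alpha M_\alpha$ in a basis of symmetric matrices. Put
$$J=\sum_\alpha I_N(\theta^\alpha,j^{M_\alpha}).$$
By the Plancherel theorem, $\|J\|^2=z\la\psi,\cD\psi\ra$. The next lemma takes the place of Varadhan's description of closed forms.

\begin{lemma}\label{flux}
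Suppose $F=F^N$ depends only on the points in the ball $B(0,N^8)$, and that $|F|\le N$, $\|F\|\le C$ and $\cE(F)\le CN^{-4}$. Then
$$N^2\la J,\nabla F\ra=\la X_N(\cD\psi),F\ra+o(1).$$
\end{lemma}

\begin{proof}
Put $r=\lceil N^{1/(10d)}\rceil$, $m=\lfloor zr^d/(8C_3^2)\rfloor$ and $r'=N^{1/4}$. Then $r\le CN^{1/20}$, and $m$ is of order $N^{1/10}$.

\emph{Step 1: removing high degrees.} We have
$$\E|\Delta^a_{x,y}F|^2\le W_*\,\E\big[W_r(x)^{-1}|\Delta^a_{x,y}F|^2\big]+4N^2\pi_z(W_r>W_*).$$
For $|x-y|\le r$ and large $N$, the left side vanishes unless $|x|\le2N^8$. The last probability decays faster than any power of $N$. So Proposition~\ref{long} gives $\sum_ne_n(r)^2\le CN^{-4}$. For $n\le2m$, the last coefficient in Lemma~\ref{rec} is at most $1/2$. Hence, for $1\le n\le m$,
$$[F_n]_r\le C\sum_{i\ge0}2^{-i}e_{n+i}(r)+2^{-m}[F_{n+m}]_r.$$
By Young's inequality and \eqref{Abound}, $[F_{\le m}]_r\le CN^{-2}$. Let $H=\eta(\cN/m)F$. Then
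\begin{equation}\label{apriori}[H]_r\le CN^{-2},\qquad[H]_1\le[F_{\le m}]_1\le CrN^{-2}.\end{equation}
Since $r/m\to0$, formulas \eqref{Abound} and \eqref{cut1} give
\begin{equation}\label{st1}\nabla H=\eta((\cN+2)/m)\nabla F+o(N^{-2})\quad\text{in }\cH.\end{equation}

\emph{Step 2: removing low frequencies.} Let $\Pi$ be the orthogonal projection in $L^2(\pi_z)$ that multiplies $\hat f_n(p_1,\dots,p_n)$ by $\prod_i\mathbf 1_{\{|p_i|>1/r'\}}$. Let $P$ be the projection in $\cH$ onto frequencies $|p|\le1/r'$ in the variable $c$. From $\hat\di_p\Pi=\mathbf 1_{\{|p|>1/r'\}}\Pi\hat\di_p$ we get
$$\Pi AH-A\Pi H=\Pi PAH,\qquad\|PAH\|\le C[H]_r\le CN^{-2}.$$
The Fourier transform in $c$ of $\Pi BH-B\Pi H$ is $(2\pi)^{-d/2}\Pi$ applied to an integral as in Lemma~\ref{quad}, with
$$b(p,p')=\big(\cos((p-p')\cdot v)-\cos((p-p')\cdot u)\big)\mathbf 1_{\{|p|\wedge|p'|\le1/r'\}}.$$
We use that lemma with $\omega_1$ and $g=C\varrho^2\mathbf 1_{\{|p|\le1/r'\}}$. By \eqref{apriori},
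$$\|\Pi BH-B\Pi H\|\le C(r')^{-d/2}m^{1/2}rN^{-2}\le CN^{-2-3/20}.$$
Thus $\Pi\nabla H=\nabla\Pi H+\Pi PAH+o(N^{-2})$. In particular, $\|\nabla\Pi H\|\le CN^{-2}$.

The operators $\Pi\,\eta((\cN+2)/m)$ commute with translations and tend strongly to the identity, so they change $J$ by $o(1)$. Together with \eqref{st1}, this gives
\begin{equation}\label{split}\la J,\nabla F\ra=\la J,\nabla\Pi H\ra+\la J,\Pi PAH\ra+o(N^{-2}).\end{equation}

\emph{Step 3: the first term in \eqref{split} is $o(N^{-2})$.} It suffices to treat one summand $I_N(\theta,j)$ of $J$. Form the operators $\Theta_\xi$ with $\iota(x)=x$ and the function $\theta_N$, and put $J'=\Theta_{\{c\}}\tau_cj\in\cH$. In kernel variables $x_i=c+y_i$, passing from $I_N(\theta,j)$ to $J'$ replaces $\theta_N(c)$ by $\theta_N(c+\max\{0,y_1,\dots,y_n\})$. We have
\begin{equation}\label{shift}\|\theta_N(\cdot+y)-\theta_N(\cdot+y')\|\le C\min\{1,|y-y'|/N\}.\end{equation}
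Integrating over $c$ first, we get $\|J'-I_N(\theta,j)\|\to0$ by dominated convergence. In the same way, $\|\varrho^{-1}(\Theta_\xi-\Theta_{\{c\}})\tau_cj\|_\cH\le C/N$ for the six sets $\xi$.

If $G\in\DD$ is local, so is $\Theta G$, and therefore
$$\int\la\tau_cj,\nabla_{c,\cdot,\cdot}\Theta G\ra_{\cH_0}\,dc=\la j,\overline\nabla\Theta G\ra=0.$$
By \eqref{cut2} and \eqref{Nbound}, it follows that $|\la J',\nabla G\ra|\le CN^{-1}\|\cN G\|$. This extends to all $G\in\DD$ by density. Since $\omega_r(p)\ge(r')^{-2}$ for $|p|>1/r'$,
$$\|\cN\Pi H\|\le m^{1/2}\|\cN^{1/2}\Pi H\|\le Cm^{1/2}(r')^2[H]_r\le CN^{-2+11/20}.$$
So $\la J',\nabla\Pi H\ra=o(N^{-2})$. As $\|\nabla\Pi H\|\le CN^{-2}$, the same holds with $I_N(\theta,j)$ in place of $J'$.

\emph{Step 4: the second term in \eqref{split}.} Let $J_0=\E J$. The Fourier transform of the $n$-th kernel of $I_N(\theta,j)$ in $(c,x_1,\dots,x_n)$ is $\hat\theta_N(p+\sum p_i)\hat j_n(p_1,\dots,p_n)$. The integral of $|\hat\theta_N(p+\sum p_i)|^2$ over $|p|\le1/r'$ is bounded, and it tends to zero whenever $\sum p_i\ne0$. Hence $\|P(J-J_0)\|\to0$. Since $\|PAH\|\le CN^{-2}$ and $H_1=F_1$,
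\begin{align*}
N^2\la J,\Pi PAH\ra&=N^2\la J_0,PAF_1\ra+o(1)\\
&=\int\sigma_N(k)\,\overline{\hat\psi(k)}\,N^{-d/2}\hat f_1(k/N)\,dk+o(1),
\end{align*}
where $\sigma_N(k)=\mathbf 1_{\{|k|\le N/r'\}}\la j^{k\otimes k},-N^2\lambda(k/N)\ra_{\cH_0}$. Now
\begin{equation}\label{taylor}-N^2\lambda(k/N)\to w^{k\otimes k},\qquad|N^2\lambda(k/N)|\le\varrho^2|k|^2.\end{equation}
So $\sigma_N\hat\psi\to zD_z\hat\psi$ in $L^2$. Since $\|f_1\|\le C$, the last integral equals $\la X_N(\cD\psi),F\ra+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varphi=\psi+\cD\psi$ and $U=(1-N^4L)^{-1}X_N(\varphi)$. Then $U$ maximizes
$$\Phi(F)=2\la X_N(\varphi),F\ra-\|F\|^2-N^4\cE(F),$$
and $\Phi(U)-\Phi(F)=\|U-F\|^2+N^4\cE(U-F)$.

\emph{Upper bound for $\Phi(U)$.} Choose $F\in\DD$ with $\Phi(F)\ge\Phi(U)-1/N$. Since $\Phi(U)\ge0$, we have $\|F\|\le C$ and $\cE(F)\le CN^{-4}$. We modify $F$ three times.

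First apply $\eta(\cN/\lceil N^5\rceil)$. By \eqref{Abound} and \eqref{cut1}, this increases $\|\nabla F\|$ by at most $CN^{-5/2}$, and afterwards $\|\cN F\|\le CN^5$. Next apply $\Theta$ with $\iota(x)=|x|$ and $\theta=\eta(\cdot/N^8)$. By \eqref{Nbound} and \eqref{cut2}, this increases $\|\nabla F\|$ by at most $CN^{-3}$. Neither operation increases $\|F\|$ or, for large $N$, changes $\la X_N(\varphi),F\ra$. Finally, truncate $F$ at $\pm N$. This increases neither $\|F\|$ nor $\cE(F)$. It changes $\la X_N(\varphi),F\ra$ by at most
$$\|X_N(\varphi)\|_{L^4}\|F\|\,\pi_z(|F|>N)^{1/4}\le CN^{-1/2}.$$

The new $F$ satisfies $\Phi(F)\ge\Phi(U)-o(1)$ and the assumptions of Lemma~\ref{flux}. Since $N^4\cE(F)\ge2N^2\la J,\nabla F\ra-\|J\|^2$, we obtain
$$\Phi(U)\le2\la X_N(\psi),F\ra-\|F\|^2+\|J\|^2+o(1)\le z\la\psi,\varphi\ra+o(1).$$

\emph{Lower bound for $\Phi(U)$.} Given $\delta\in(0,1)$, choose local $g_\alpha\in\DD$ of mean zero with $\|w^{M_\alpha}+\overline\nabla g_\alpha-j^{M_\alpha}\|\le\delta$. Put
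\begin{equation}\label{test}F=X_N(\psi)+N^{-2}\sum_\alpha G_\alpha,\qquad G_\alpha=\int\theta^\alpha_N(x)\tau_xg_\alpha\,dx.\end{equation}
Distant translates of $g_\alpha$ are independent, so $\|G_\alpha\|\le C$. Also,
$$\nabla_{c,u,v}G_\alpha=\tau_c\int\theta_N^\alpha(c+x)\nabla_{0,u,v}\tau_xg_\alpha\,dx.$$
By \eqref{shift} and dominated convergence, $\nabla G_\alpha=I_N(\theta^\alpha,\overline\nabla g_\alpha)+o(1)$. By \eqref{taylor}, $N^2\nabla X_N(\psi)=\sum_\alpha I_N(\theta^\alpha,w^{M_\alpha})+o(1)$. Hence $\|N^2\nabla F-J\|\le C\delta+o(1)$ and $\Phi(F)\ge z\la\psi,\varphi\ra-C\delta-o(1)$, with $C$ independent of $\delta$.

\emph{Conclusion.} For this $F$, the two bounds give $\|U-F\|^2+N^4\cE(U-F)\le C\delta+o(1)$. Letting $\delta\to0$, we find that
\begin{equation}\label{resolv}\|U-X_N(\psi)\|\to0,\qquad\|N^2\nabla U-J\|\to0.\end{equation}
The set $(1+\cD)C_0^\infty$ is dense in $L^2(\R^d)$. So $(1-N^4L)^{-1}X_N(\varphi)-X_N((1+\cD)^{-1}\varphi)\to0$ for all $\varphi\in L^2$. The same then holds for polynomials in the resolvents, and \eqref{maineq} follows by the Weierstrass theorem.

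In particular, $S(k/N,N^4t)\to e^{-tD_z(k)}$ locally in $L^2(dk)$. By Theorem~\ref{relax}, $e^{-tD_z(k)}\le C(z)/(t|k|^4)$ for a.a.\ $k$, hence for all $k\ne0$. Now take $t=eC(z)/|k|^4$.
\end{proof}

\begin{corollary}
Let $d\in\{2,3\}$, $z>0$ and $\varphi,\psi\in L^1\cap L^2(\R^d)$. Put $\mathfrak p(y)=(2\pi)^{-d}\int e^{ik\cdot y-D_z(k)}dk$. As $t\to\infty$, uniformly in $y\in\R^d$,
$$\operatorname{Cov}\Big(\sum_{x\in\gamma_0}\varphi(x),\sum_{x\in\gamma_t}\psi(x-y)\Big)=z\,t^{-d/4}\,\mathfrak p(t^{-1/4}y)\int\varphi\int\psi+o(t^{-d/4}).$$
\end{corollary}

\begin{proof}
The covariance equals $z\int e^{ik\cdot y}\hat\varphi(k)\overline{\hat\psi(k)}S(k,t)\,dk$. By Theorem~\ref{relax}, the region $|k|>1$ contributes $O(t^{-1})$. In the rest substitute $k\to t^{-1/4}k$. Then $S(t^{-1/4}k,t)\to e^{-D_z(k)}$ locally in measure. On $|k|\le t^{1/4}$ it is dominated by $\min\{1,C|k|^{-4}\}$, which is integrable for $d\le3$.
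\end{proof}

\section{Convergence to an Ornstein--Uhlenbeck process}\label{s6}

Define the fluctuation field by $Y^N_t(\varphi)=X_N(\varphi)(\gamma_{N^4t})$. Let $Y$ be the centered Gaussian field with covariance $z\la\varphi,e^{-|t-s|\cD}\psi\ra$. It is the stationary solution of
$$\di_tY=-\cD Y+\sqrt{2z\cD}\,\dot W,$$
where $\dot W$ is space-time white noise.

\begin{theorem}\label{OU}
Under the assumptions of Theorem~\ref{main}, the finite-dimensional distributions of $Y^N$ converge to those of $Y$, for every $z>0$.
\end{theorem}

\begin{proof}
Let $\psi,U,J$ be as in Section~\ref{s5}, and extend $\cE$ bilinearly to complex functions. Put $\epsilon(x)=e^{ix}-1-ix$. For $Z\in L^1(dc\otimes\mu\otimes\pi_z)$, define $\mathcal MZ\in L^1(\pi_z)$ by
$$\E[H\,\mathcal MZ]=\int H(\gamma\cup\{c\pm u\})\,Z\,dc\,d\mu\,d\pi_z,\qquad H\text{ bounded}.$$
The map $\mathcal M$ is a contraction that commutes with translations. For bounded $H\in D(\cE)$, formula \eqref{form} and the symmetry of $\mu$ give
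\begin{equation}\label{chain}\cE(e^{iU},H)=i\,\cE(U,e^{iU}H)-2\,\E\big[He^{iU}\mathcal M\epsilon(\nabla U)\big].\end{equation}

We have $|\epsilon(x)-\epsilon(y)|\le|x-y|(|x|+|y|)$ and $|\epsilon(x)+x^2/2|\le x^2(1\wedge|x|)$. By \eqref{resolv} and dominated convergence, $2N^4\epsilon(\nabla U)+J^2\to0$ in $L^1$. Replace $\theta^\alpha(c/N)$ by $\theta^\alpha(\lfloor c\rfloor/N)$ in $J$, which changes $J$ by $o(1)$. Then $\mathcal M(J^2)$ becomes
$$\sum_{\alpha,\alpha'}N^{-d}\sum_{s\in\Z^d}(\theta^\alpha\theta^{\alpha'})(s/N)\,\tau_sZ_{\alpha\alpha'}$$
with fixed $Z_{\alpha\alpha'}\in L^1(\pi_z)$. Approximating these by bounded local functions, we see that this sum converges in $L^1$ to its limiting mean $\|J\|^2=z\la\psi,\cD\psi\ra$. Furthermore, $-N^4LU=X_N(\cD\psi)+o(1)$ by \eqref{resolv}.

Put $G=(1-N^4L)^{-1}$ and
$$E(\psi)=e^{iX_N(\psi)+z\|\psi\|^2/2},\qquad E'(\psi)=-\big(iX_N(\cD\psi)+z\la\psi,\cD\psi\ra\big)E(\psi).$$
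Multiply \eqref{chain} by $N^4$ and take $H=GH_0$, with arbitrary $|H_0|\le1$. The preceding limits give
\begin{equation}\label{genconv}(G-1)E(\psi)-GE'(\psi)\to0\quad\text{in }L^1(\pi_z).\end{equation}
The left side is continuous in the Sobolev $H^4$-norm of $\psi$, uniformly in $N$. So \eqref{genconv} holds for all Schwartz functions $\psi$.

Let $\psi_s=e^{-s\cD}\psi$ and $T_t=e^{tN^4L}$. Then
$$\frac d{ds}T_{t-s}GE(\psi_s)=T_{t-s}\big(GE'(\psi_s)-(G-1)E(\psi_s)\big).$$
By \eqref{genconv} and bounded convergence, the function $V=T_tE(\psi)-E(\psi_t)$ satisfies $GV\to0$ in $L^1$. It is uniformly bounded, and $N^4\cE(V,\overline V)\le C$ because $|\nabla e^{iX}|\le|\nabla X|$. Hence
$$\|V\|^4\le\E[\overline V\,GV]\,\big(\|V\|^2+N^4\cE(V,\overline V)\big)\to0.$$
We have shown that, in $L^2(\pi_z)$,
$$T_te^{iX_N(\psi)}=e^{iX_N(\psi_t)-z(\|\psi\|^2-\|\psi_t\|^2)/2}+o(1).$$
For $Y$, the corresponding identity is exact. By the Markov property and induction on the number of times, the convergence of joint characteristic functions reduces to a single time. There it is the central limit theorem for $\pi_z$.
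\end{proof}

\section{Low density}\label{s7}

Taking $g=0$ in \eqref{var} gives the mean-field value of $D_z$, which is proportional to $z$. For jumps of finite range, the true value is far smaller.

\begin{theorem}\label{low}
Assume in addition that $q(x,h)=0$ for $|x|>r_0$. Then, for small $z$ and $|k|=1$,
$$\exp\big(-Cz^{-\frac1{d-1}}|\log z|^{\frac d{d-1}}\big)\le D_z(k)\le\exp\big(-C^{-1}z^{-\frac1{d-1}}\big).$$
If instead $d=1$, then $D_z=0$ for small $z$.
\end{theorem}

\begin{proof}
The lower bound is contained in Theorems~\ref{relax} and~\ref{main}. For the upper bound we merge balls, as in the vortex ball construction \cite{Jer,San}.

For a finite set $\xi$, let $B_\xi$ be the closed ball of radius $r_0|\xi|$ about its barycenter $\bar\xi$. If $\xi,\xi'$ are disjoint and their balls meet, then $|\overline{\xi\cup\xi'}-\bar\xi|\le r_0|\xi'|$. Hence $B_\xi\cup B_{\xi'}\subset B_{\xi\cup\xi'}$. Given a finite configuration, start from singletons and keep merging blocks whose balls meet. Since balls only grow, any two available mergers can be continued to a common partition. By induction on the number of blocks, the final blocks do not depend on the order of merging. We call them \emph{clusters}. They have three properties:
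\begin{itemize}
\item[(i)] A cluster lies in its ball, and the balls of different clusters are disjoint.
\item[(ii)] A cluster, taken alone, forms a single cluster. It lies in one cluster of any configuration that contains it.
\item[(iii)] A jump changes neither the partition of the particles into clusters nor their barycenters.
\end{itemize}
For (iii), note that $|u|,|v|\le r_0/2$ for $\mu$-a.a.\ $(u,v)$, and merge the jumping pair first.

Let $n\ge2$ and $R=2r_0n+d$. Define
$$g(\gamma)=-\frac12\sum_\xi\sum_{x\in\xi}(x-\bar\xi)\cdot M(x-\bar\xi),$$
where $\xi$ runs over the clusters of $\gamma\cap B(0,R)$ with $|\xi|\le n$ and $\bar\xi\in[0,1)^d$. By (i), $|g|\le Cn^3|M|$. Only translates $\tau_xg$ with $|x|\le2R$ contribute to $\overline\nabla g$. So $|w^M+\overline\nabla g|\le Cn^{d+3}|M|$.

Suppose that $|\gamma\cap B(0,3R)|\le n-2$, and let $\zeta$ be $\gamma\cup\{\pm u\}$ or $\gamma\cup\{\pm v\}$. All clusters of $\zeta\cap B(0,3R)$ have diameter at most $2r_0n$. By (ii), for $|x|\le2R$, the configurations $\zeta\cap B(x,R)$ and $\zeta\cap B(0,3R)$ therefore have the same clusters with barycenter in $x+[0,1)^d$. By (iii), only the cluster of the jumping pair contributes to $\overline\nabla g$. It contributes $-w^M$ for a set of $x$ of measure one. Thus $w^M+\overline\nabla g=0$ on this event.

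The complementary event has probability at most $(Czn^d)^{n-1}/(n-1)!$. Consequently,
$$\sigma(M)\le Cz^2|M|^2n^{2d+6}(Czn^{d-1})^{n-1}.$$
For $d\ge2$, take $n$ to be the integer part of a small multiple of $z^{-1/(d-1)}$. For $d=1$ and $Cz<1$, let $n\to\infty$.
\end{proof}

\begin{remark}
The construction \eqref{test} does not use $d\ge2$. When $\sigma=0$, it approximates $X_N(\psi)$ by functions $F$ with $N^4\cE(F)$ arbitrarily small. Hence, for $d=1$, finite range and small $z$, we have $Y_t^N(\psi)-Y_0^N(\psi)\to0$ in $L^2$. The fluctuation field is then frozen on the subdiffusive time scale.
\end{remark}

\end{document}
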